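# Sarnak's conjecture for interval exchanges, sequences of linear complexity and morphic sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Möbius and Liouville functions are orthogonal, with ordinary averages, to every orbit of every interval exchange transformation, to every sequence of linear word complexity, to every morphic sequence, and to every uniquely ergodic rank-one system. The only deep arithmetic input is the recent two-point Chowla theorem, which disposes of singular spectrum. Absolutely continuous spectrum is handled by a new theorem on joinings of prime powers of finite rank systems.

## 1. Introduction

Sarnak's conjecture asserts that
$$\frac1N\sum_{n\le N}\mu(n)f(T^ny)\to0 \tag{1}$$
for every zero entropy homeomorphism $T$ of a compact metric space $Y$, every $f\in C(Y)$ and every $y\in Y$.

### Previous results

- **Linear complexity.** Frantzikinakis and Host [FH] proved the *logarithmically averaged* form of (1) for zero entropy systems with countably many ergodic measures, including subshifts of linear complexity. For such systems, (1) holds along a set of $N$ of logarithmic density one [GLR]. Full convergence was known under subpolynomial measure complexity [HWY].
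- **Interval exchanges.** Chaika and Eskin [CE] proved (1) for almost every exchange of three intervals. Kanigowski, Lemańczyk and Radziwiłł [KLR] proved it for almost every exchange of any number of intervals.
- **Substitutions.** Müllner [Mu] settled constant length. Drmota, Müllner and Spiegelhofer [DMS] treated the parity of the Zeckendorf digit sum and asked for all morphic sequences. General substitutions are Question 8 of [FKL].
- **Rank one.** Bourgain [Bo] and El Abdalaoui, Lemańczyk and de la Rue [ELR] treated constructions with restrictions on the cutting and spacer parameters.

In 2026 OpenAI proved the two-point Chowla conjecture. We use it in the following form ([OAI, Proposition 2.1], as quoted in [WY, §3]; see also [Li]): for fixed $h,q\ge1$ and $r\in\mathbb Z$,
$$\sum_{n\le N,\ n\equiv r\ (q)}\lambda(n)\lambda(n+h)=o(N).$$
We have $\mu=\lambda\mu^2$, and $\mu^2$ is approximable in density by periodic sequences. Hence both $u=\lambda$ and $u=\mu$ satisfy
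$$\frac1N\sum_{n\le N}u(n+h)\overline{u(n)}\to0\qquad\text{for all }h\ge1. \tag{2}$$

### New results

**Definition.** An ergodic automorphism $T$ of a standard probability space $(X,m)$ has *balanced finite rank* if there are $d\in\mathbb N$, integers $H_k\to\infty$, and for each $k$ at most $d$ disjoint Rokhlin towers with heights in $[H_k,dH_k]$, such that $f_k\to f$ in $L^2$ for every $f\in L^2(m)$. Here $f_k$ equals the mean of $f$ on each level, and $0$ off the towers.

**Theorem A.** *Let $u$ be multiplicative, with $|u|\le1$, and suppose that it satisfies (2). Let $T$ be a homeomorphism of a compact metric space $Y$ with at most countably many ergodic measures, each having singular spectrum or balanced finite rank. Then $\frac1N\sum_{n\le N}u(n)f(T^ny)\to0$ for all $f\in C(Y)$ and $y\in Y$.*

**Corollary B.** *We have $\sum_{n\le N}\mu(n)a(n)=o(N)$, and likewise for $\lambda$, in each of the following cases.*

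1. *The sequence $a$ is finite-valued, and its number $c(n)$ of factors of length $n$ satisfies $\liminf c(n)/n<\infty$.*
2. *$a(n)=f(T^nx)$, where $T$ is any interval exchange transformation, $x$ is any point, and $f$ is continuous on the closed interval or is a step function.*
3. *The sequence $a$ is morphic.*
4. *$a(n)=f(T^ny)$, where $f$ is continuous and $(Y,T)$ is uniquely ergodic with a rank-one measure.*

Case 1 includes every point of every primitive substitution subshift. Theorem A does not depend on the preprint [OAI], which is used only to verify (2) for $\mu$ and $\lambda$.

Condition (2) immediately gives orthogonality to systems with singular spectrum. It cannot give more by itself: the Rudin–Shapiro sequence satisfies (2), is morphic, and has linear complexity. The main work is therefore the following purely ergodic statement. Call $f\in L^2(m)$ *$A$-flat* if its spectral measure is at most $A$ times Lebesgue measure, and *flat* if it is $A$-flat for some $A$.

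**Theorem C.** *Let $(X,m,T)$ have balanced finite rank, and let $A,\varepsilon>0$. There is a constant $C$ with the following property. Let $\mathcal P$ be a set of primes in an interval $(P,2P]$, and let $(Z,\rho,S)$ be an ergodic system. For $p\in\mathcal P$, let $x_p:Z\to X$ satisfy $x_p\circ S=T^p\circ x_p$ and have law $\pi_p\ll m$, and let $f_p$ be $A$-flat with $\|f_p\|_{L^2(\pi_p)}\le1$. Then, whenever $\|w\|_{L^2(\rho)}\le1$,*
$$\#\Big\{p\in\mathcal P:\ \Big|\int w\,f_p(x_p)\,d\rho\Big|\ge\varepsilon\Big\}\le C.$$

### Method

The starting point is Mercat's treatment of eigenvalues of morphic subshifts [Me]. A linear form on letter counts that vanishes on the cycles of a finite graph is a coboundary, so it is bounded on the language. Moreover the cycles span a rational space, so a relation in one direction passes to all conjugate directions.

We apply this idea to the overlaps between tower names in a joining of $T^p$ and $T^q$. Absolutely continuous correlation makes the set of overlaps finite. The offset of an overlap then gives a coboundary relation, which forces bounded discrepancy in every direction (§4). A second finite graph argument, modulo $p$, shows that certain self-joinings of $T^p$ are self-joinings of $T$. This produces more self-joinings than Bessel's inequality allows (§5). The exceptional primes are treated in §6.

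The study of finite rank joinings through overlapping tower names goes back to work such as King's [Ki]. The deduction of Theorem A follows Kátai [Ka] and Bourgain, Sarnak and Ziegler [BSZ].

## 2. Two Bessel inequalities

In §§2–6, $(X,m,T)$ has balanced finite rank, $Uf=f\circ T$, and $\mathcal H_{ac}\subset L^2(m)$ is the absolutely continuous subspace. Flat functions are dense in $\mathcal H_{ac}$. We use Chacon's theorem that spectral multiplicity is at most the rank, hence at most $d$ (see [Fe]).

Pass to a subsequence, discard towers whose measure tends to $0$, and enlarge $d$. Then the towers are indexed by a fixed set of *types* $a$, with heights $h_{k,a}$ and bases $B_{k,a}$ satisfying
$$m(B_{k,a})\ge \frac1{dH_k}.$$
We usually suppress $k$.

Give $\mathbb C^L$ the inner product $\langle z,z'\rangle=\frac1L\sum z_i\overline{z'_i}$. For $j\in\mathbb Z$, let $W_a(j)$ be the mean of $f$ on $T^jB_a$. Given $p,L\ge1$, define the *rows* of $f$ and the *window* of $x$ by
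$$W_{a,j}=\big(W_a(j+pi)\big)_{0\le i<L},\qquad z(x)=\big(f_k(T^{pi}x)\big)_{0\le i<L}.$$
If $x$ lies in level $j$ of tower $a$ and $j+p(L-1)<h_a$, then $z(x)=W_{a,j}$.

**Lemma 1.** *If $f$ is $A$-flat and $pL\le H$, then for each type $a$ and each $z\in\mathbb C^L$,*
$$\sum_{j\in\mathbb Z}|\langle z,W_{a,j}\rangle|^2\le Ad\,\frac HL\,\|z\|^2.$$

*Proof.* Put $F=\sum_i z_i1_{T^{pi}B_a}$. Then $\|F\|^2=Lm(B_a)\|z\|^2$ and $\langle F,U^jf\rangle=Lm(B_a)\langle z,W_{a,j}\rangle$. Flatness gives $\sum_j|\langle F,U^jf\rangle|^2\le A\|F\|^2$. ∎

**Lemma 2.** *Let $x,x_1,\dots,x_N$ be random points of $X$, each with law $m$. Suppose that each pair $(x,x_i)$ has a $T\times T$-invariant law, and that $x_1,\dots,x_N$ are almost surely distinct. If $g$ is $1$-flat and $f\in L^2(m)$, then*
$$\sum_{i}\big|\mathbb E f(x)\overline{g(x_i)}\big|^2\le12d^3\|f\|^2.$$

*Proof.* Let $L=\lfloor H/2\rfloor$, and let $E_k$ be the union of the lowest $L$ levels of one tower. Along a subsequence, $m(E_k)\to\beta\ge1/(2d)$. Since $m(E_k\triangle TE_k)\to0$, ergodicity gives $1_{E_k}\to\beta$ weak-$*$ in $L^\infty(m)$.

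By the ergodic theorem,
$$c_{i,k}=\frac1L\sum_{n<L}f(T^nx)\overline{g_k(T^nx_i)}$$
converges in $L^1$ to a variable $c_i$ with $\mathbb Ec_i=\mathbb Ef(x)\overline{g(x_i)}$.

Unions of levels approximate each set of a countable separating family. So, with probability tending to $1$, no two of the $x_i$ lie in the same level. On that event, apply Lemma 1 to $g$ with $p=1$ and $z=(f(T^nx))_{n<L}$. For every unit vector $(\alpha_i)\in\ell^2$ it gives
$$\Big|\sum_i\alpha_i1_{E_k}(x_i)c_{i,k}\Big|\le(3d)^{1/2}\|z\|.$$
The $c_{i,k}$ are uniformly integrable. Taking expectations and limits gives $\beta|\sum_i\alpha_i\mathbb Ec_i|\le(3d)^{1/2}\|f\|$. ∎

## 3. Limit tilings

Fix a nonprincipal ultrafilter on the indices $k$. In §§3–6, limits in $k$ are taken along it.

For a probability space $(Z,\rho)$, let $(Z^*,\rho^*)$ be its ultrapower with Loeb measure. Thus the ultraproduct of measurable sets $E_k$ has measure $\lim\rho(E_k)$, and limits of uniformly bounded functions commute with integration. If $\varphi_k\to0$ in probability, then $\lim\varphi_k(z_k)=0$ for almost every $z=(z_k)$. Formulas and counting statements in ultrapowers are read coordinatewise, for ultrafilter-almost all $k$.

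Let $G=\mathbb Z^*$. It is an ordered torsion-free group containing $H=(H_k)$ and $h_a=(h_{k,a})$, and $G/pG=\mathbb Z/p\mathbb Z$. Each $n\in G$ gives a measure-preserving map $T^n$ of $X^*$. On the subgroup $G_0=\{n:|n|\le CH\text{ for some }C\in\mathbb N\}$, define the homomorphism
$$\ell(n)=\lim n_k/H_k\in\mathbb R.$$

A *tile* of $x\in X^*$ of type $a$ is an interval $[s,s+h_a)\subset G_0$ with $T^sx\in B_a$. Tiles are disjoint, and their images under $\ell$ have lengths in $[1,d]$.

The towers have total measure tending to $1$, and the levels within $\eta H$ of their ends have measure $O(\eta)$. Hence, for almost every $x$, each rational number lies in the interior of the image of a tile. These images therefore tile $\mathbb R$.

List the tiles in order, with initial points $s_i(x)$ and types $a_i(x)$, for $i\in\mathbb Z$. Put
$$t_i=\ell(s_i),\qquad e_i=s_i-s_{i-1},$$
with the indexing chosen so that $t_0<0<t_1$. We call $t_i$ a *boundary* and $e_i$ its *step*. We have $\ell(e_i)=\ell(h_{a_{i-1}})$. However, the orbit may spend time outside the towers, so $e_i$ could a priori take infinitely many values.

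For primes $p,q$, a *$(p,q)$-joining* is a $T^p\times T^q$-invariant probability measure on $X^2$ whose marginals are absolutely continuous with respect to $m$. We use two facts.

**(F1)** *If $\pi\ll m$ is a $T^p$-invariant probability measure, then $\pi\le pm$, and the sequence $(a_i,t_i,e_i)_i$ has the same law under $\pi^*$ as under $m^*$.*

Indeed, $\frac1p\sum_{j<p}T^j\pi=m$ by ergodicity, and the sequence is almost surely unchanged by $x\mapsto Tx$.

**(F2)** *Let $\rho$ be a $(p,q)$-joining and $f,g\in L^2(m)$. Let $c$ be the conditional expectation of $f\otimes\bar g$ on the invariant $\sigma$-algebra. For $\rho^*$-almost every $(x,y)$, the mean of $f_k(T^{pn}x)\overline{g_k(T^{qn}y)}$ over every interval of $G_0$ of positive $\ell$-length has limit $\lim c(x_k,y_k)$. The analogous statements hold for $|f_k|^2$ and $|g_k|^2$.*

For the countably many intervals $[tH,t'H)$ with $t,t'\in\mathbb Q$, this follows from the $L^1$ ergodic theorem, since $f_k\to f$ and $g_k\to g$ in $L^2$ of the marginals. Other intervals follow by approximation and Cauchy–Schwarz.

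## 4. The offset coboundary

Call a $(p,q)$-joining $\rho$ *active* if $p\ne q$, $\rho$ is ergodic, and $\int f\otimes\bar g\,d\rho\ne0$ for some $f,g\in L^2(m)$, at least one of which is flat.

For a pair $(x,y)$, define
$$I_i=[t_i(x)/p,\ t_{i+1}(x)/p),\qquad I'_j=[t_j(y)/q,\ t_{j+1}(y)/q),$$
$$\delta_{ij}=q\,s_i(x)-p\,s_j(y).$$
We call $(i,j)$ an *overlap* if $I_i\cap I'_j\ne\emptyset$, and $\delta_{ij}$ its *offset*.

**Lemma 3.** *If $\rho$ is active, there is a finite set $D\subset G$ that almost surely contains the offsets of all overlaps.*

*Proof.* By symmetry, assume that $f$ is flat and $c=\int f\otimes\bar g\,d\rho\ne0$. Fix $0<\eta\le1/(4\max(p,q))$ and put $L=\lfloor\eta H/4\rfloor$.

An overlap of length greater than $\eta$ contains a range of times $[n,n+L)$ for which the level $l'=qn-s_j(y)$ has the form $qLb+r$. Here $0\le r<q$, and $b$ is a nonnegative integer bounded in terms of $d$ and $\eta$. The $g$-window of $T^{qn}y$, with step $q$, therefore belongs to a fixed finite list of rows.

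By (F2), this window has finite limiting norm, and its inner product with the $f$-window of $T^{pn}x$ has limiting modulus $|c|$. The latter window is the row $W_{a_i,l}$, where $l=pn-s_i(x)$. Lemma 1 bounds the number of such rows uniformly in $k$. So $l$ lies in a fixed finite subset of $G$, and $\delta_{ij}=pl'-ql$ lies in a finite set $D_\eta$.

All the intervals $I_i,I'_j$ have length at least $4\eta$. If $(i,j)$ is an overlap of length at most $\eta$, then one of $(i,j\pm1)$ has length greater than $\eta$. Hence $\ell(\delta_{ij})\in\ell(D_\eta)\pm p\ell(h_a)$ for some $a$.

The length of an overlap is determined by the two types and $\ell(\delta_{ij})$. So only finitely many lengths occur, and they are all positive. Take $D=D_{\eta'}$, with $\eta'\le\eta$ smaller than all of them. ∎

**Standing assumption.** Until the proof of Theorem C, assume that at least one active joining exists.

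**Lemma 4.** *The steps $e_i(x)$ almost surely lie in a fixed finite set.*

*Proof.* Take an active $(p,q)$-joining with $p<q$, and put $D'=D-D$. Compare the offsets on the two sides of a boundary $t_i(x)$. There are two possibilities:

- The point $t_i(x)/p$ is interior to some $I'_j$, and $qe_i(x)\in D'$.
- We have $t_i(x)/p=t_j(y)/q$ for some $j$, and $qe_i(x)-pe_j(y)\in D'$.

Define increasing finite subsets of $G\otimes\mathbb Q$ by
$$E_0=\emptyset,\qquad E_{n+1}=\{(\delta+pe)/q:\ \delta\in D',\ e\in E_n\cup\{0\}\}.$$
Let $\Lambda\subset\mathbb R$ be the group generated by the numbers $\ell(h_a)$. We claim that almost surely *any two boundaries whose steps are not in $E_n$ differ by an element of $p^n\Lambda$.* By (F1), this statement for $x$ is equivalent to the same statement for $y$.

The claim is clear for $n=0$. Suppose that two boundaries of $x$ have steps outside $E_{n+1}$ and differ by $\Delta\in\Lambda$. Both fall under the second possibility, and the corresponding steps of $y$ are outside $E_n$. By induction, $q\Delta/p\in p^n\Lambda$. Since $p$ and $q$ are coprime, $\Delta\in p^{n+1}\Lambda$. This proves the claim.

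The group $\Lambda$ is finitely generated, so $\bigcap_np^n\Lambda=0$. Thus at most one boundary has its step outside $E=\bigcup E_n$. The events that such a boundary lies in $[j,j+1)$, for $j\in\mathbb Z$, are disjoint. They have equal measure because $T^H$ preserves $m^*$. So almost surely all steps lie in $E$.

Let $F$ be the group generated by $D'$. Then $E\subset\mathbb Z[1/q]F$, and $E$ is bounded in $F\otimes\mathbb R$ because $p<q$. The same induction with $x$ and $y$ exchanged shows that all steps lie in $\mathbb Z[1/p]F$. They therefore lie in a bounded subset of the lattice $\mathbb Z[1/p]F\cap\mathbb Z[1/q]F=F$. ∎

Let $\Gamma\subset G$ be generated by the finitely many steps that occur with positive probability. Fix a norm on $\Gamma\otimes\mathbb R$ in which nonzero elements of $\Gamma$ have norm at least $1$. For $t\ge0$, put
$$v(x,t)=s_i(x)-s_0(x)\in\Gamma\qquad\text{when }t_i\le t<t_{i+1}.$$
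Birkhoff's theorem for $T^H$ shows that the *drift*
$$\nu(x)=\lim_{t\to\infty}v(x,t)/t\in\Gamma\otimes\mathbb R$$
exists almost everywhere. It need not be constant.

**Lemma 5.** *Under every active joining, $\nu(x)=\nu(y)$ almost surely. Moreover, there is a constant $C_0$ such that, for $m^*$-almost every $x$,*
$$|v(x,t)-t\nu(x)|\le C_0\qquad(t\ge0).$$

*Proof.* Under an active $(p,q)$-joining, Lemma 3 gives the coboundary relation
$$q\,v(x,pt)-p\,v(y,qt)\in(D-D)\cap\Gamma. \tag{3}$$
The left side is bounded in $\Gamma\otimes\mathbb R$, so the drifts agree.

Fix one active joining with $p<q$. Let $C$ bound the norm of (3), and put $r=q/p$. For $1\le s<\infty$, let $\Delta(t)=\|v(\cdot,t)-t\nu\|_{L^s(m^*)}$. By (3) and (F1), $q\Delta(pt)\le p\Delta(qt)+C$. Iterating gives
$$\Delta(t)\le r^{-n}\Delta(r^nt)+\frac C{q-p}.$$
Dominated convergence gives $\Delta(t)=o(t)$, so $\Delta(t)\le C/(q-p)$. Let $s\to\infty$ for rational $t$, and then use right continuity in $t$. ∎

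There are only countably many rational subspaces of $\Gamma\otimes\mathbb R$. Choose one, $V$, such that
$$X_0=\{x\in X^*:\ V\text{ is the smallest rational subspace containing }\nu(x)\}$$
has positive measure. Put $\Gamma_0=\Gamma\cap V$. Call a prime $p$ *resonant* if $\Gamma_0\subset pG$.

From now on, constants may depend on all these fixed data, but not on the primes or joinings under discussion.

## 5. Non-resonant primes

**Lemma 6.** *There is $p_0$ with the following property. Let $p\ge p_0$ be non-resonant, and let $\kappa$ be a $(p,p)$-joining under which $\nu(x)=\nu(x')$ almost surely. Then $\kappa$ is $T\times T$-invariant. In particular, $T^p$ is ergodic.*

*Proof.* Take a $\kappa^*$-typical pair $(x,x')$ with $x\in X_0$. For $i\ge1$, define $j=j(i)$ by $t_j(x')\le t_i(x)<t_{j+1}(x')$. Define the *state*
$$\sigma_i=\big(a_i(x),\ a_j(x'),\ s_i(x)-s_j(x')\big).$$
Its last entry equals $s_0(x)-s_0(x')+v(x,t_i(x))-v(x',t_i(x))$. By Lemma 5, at most $N$ states occur along this pair, with $N$ independent of $p$, $\kappa$ and the pair.

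*We claim that, for large non-resonant $p$, the residue of $s_i(x)$ modulo $pG$ is not a function of $\sigma_i$.*

Suppose that it is. Consider the graph with an edge $\sigma_{i-1}\to\sigma_i$ labelled $e_i(x)$ for each $i\ge2$. The labels along any cycle then have sum in $pG$. Let $\mathcal Z\subset\Gamma$ be the set of those sums of at most $N$ steps that lie in $pG$.

By erasing cycles, $s_i(x)-s_1(x)$ is a sum of elements of $\mathcal Z$ and of fewer than $N$ steps. Hence $\nu(x)$ lies in the real span of $\mathcal Z$. This span is rational, so it contains $V$. Therefore $n\Gamma_0$ lies in the group generated by $\mathcal Z$, for some $n=n(\mathcal Z)\ge1$.

Only finitely many sets $\mathcal Z$ are possible, so $n$ is bounded independently of $p$. If $p>n$, then $n\Gamma_0\subset pG$ implies that $p$ is resonant. This proves the claim.

Now let $f,g$ be bounded. For $r\in\mathbb Z/p\mathbb Z$, let $\varphi_r$ be the conditional expectation of $U^rf\otimes\overline{U^rg}$ on the $T^p\times T^p$-invariant $\sigma$-algebra of $\kappa$. Write $\varphi_r^*=\lim\varphi_r(x_k,x'_k)$. By (F2), applied to the translates of $\kappa$, this is the limiting mean of
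$$f_k(T^nx)\overline{g_k(T^nx')}$$
over the $n\equiv r\pmod p$ in any interval of positive $\ell$-length.

By the claim, some state occurs at two positions whose difference $\gamma$ is not in $pG$. The displayed sequence is identical on the two corresponding overlaps, which are translates of each other by $\gamma$. Hence $\varphi^*_{r+\gamma}=\varphi^*_r$ for all $r$. Since $p$ is prime, $\varphi_1^*=\varphi_0^*$ almost everywhere on $\{x\in X_0\}$.

If the invariant measure $|\varphi_1-\varphi_0|\kappa$ were nonzero, its normalized first marginal $\pi$ would satisfy $\pi^*(X_0)=0$. This contradicts (F1). So $\varphi_1=\varphi_0$, and integrating shows that $\kappa$ is $T\times T$-invariant.

For the last assertion, apply this to the diagonal measure over an ergodic component of $T^p$. ∎

**Proposition 7.** *Let $p\ne q$ be non-resonant primes, both at least $p_0$, and let $\rho$ be an ergodic $(p,q)$-joining. For $f\in\mathcal H_{ac}$ and $g\in L^2(m)$,*
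$$\Big|\int f\otimes\bar g\,d\rho\Big|\le\Big(\frac{12d^4}{q}\Big)^{1/4}\|f\|\,\|g\|.$$

*Proof.* By Lemma 6, both marginals equal $m$. Define $J$ by $\langle f,Jg\rangle=\int f\otimes\bar g\,d\rho$, so that $JU^q=U^pJ$. We may assume that $J^*$ does not vanish on $\mathcal H_{ac}$. Then $\rho$ is active.

The active joinings
$$\rho_{ij}=(T^i\times T^j)\rho\qquad(i\in\mathbb Z,\ 0\le j<q)$$
are pairwise distinct. Indeed, $\rho_{ij}=\rho_{i'j'}$ with $(i,j)\ne(i',j')$ would make $\rho$ invariant under $T^n\times\mathrm{Id}$, where $n=q(i-i')-p(j-j')\ne0$. The Riemann–Lebesgue lemma would then give $J^*\mathcal H_{ac}=0$. Being ergodic and distinct, the $\rho_{ij}$ are mutually singular.

Choose $y$ with law $m$. Conditionally independently given $y$, choose $x$ and the $x_{ij}$ so that $(x,y)$ has law $\rho$ and $(x_{ij},y)$ has law $\rho_{ij}$. By mutual singularity, the $x_{ij}$ are almost surely distinct.

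By Lemma 5, the law of $(x,x_{ij})$ is a $(p,p)$-joining with equal drifts. By Lemma 6 it is $T\times T$-invariant. Also
$$\mathbb Ef(x)\overline{g(x_{ij})}=\langle J^*f,\,U^{-j}J^*U^ig\rangle=\langle JU^jJ^*f,\,U^ig\rangle.$$
Thus, for every $1$-flat $g$, Lemma 2 gives
$$\sum_{0\le j<q}\ \sum_{i\in\mathbb Z}|\langle JU^jJ^*f,U^ig\rangle|^2\le12d^3\|f\|^2. \tag{4}$$

Write $\mathcal H_{ac}$ as an orthogonal sum of at most $d$ cyclic spaces, with generators $g_l$ whose spectral densities are indicator functions. Then $\sum_{l,i}|\langle F,U^ig_l\rangle|^2=\|F\|^2$ for $F\in\mathcal H_{ac}$. The operator $JU^jJ^*$ commutes with $U^p$, so it preserves $\mathcal H_{ac}$. Summing (4) over $g=g_l$ gives
$$\sum_{0\le j<q}\|JU^jJ^*f\|^2\le12d^4\|f\|^2.$$

Finally, $J^*J$ is the operator of the $(q,q)$-joining formed by two conditionally independent copies of $y$ given $x$. Their drifts agree, so $J^*J$ commutes with $U$ by Lemma 6. All $q$ terms of the last sum therefore equal $\|JJ^*f\|^2$. The result follows from $\|J^*f\|^2\le\|JJ^*f\|\,\|f\|$. ∎

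## 6. Resonant primes

**Proposition 8.** *Given $A>0$ and $0<\varepsilon<1$, there is $C$ with the following property. Let $p$ be prime, let $\pi\ll m$ be an ergodic $T^p$-invariant probability measure, and let $f$ be $A$-flat with $\|f\|_{L^2(\pi)}\le1$. Then there are at most $C$ resonant primes $q\in(p/2,2p)\setminus\{p\}$ for which some ergodic $(p,q)$-joining $\rho$ with first marginal $\pi$, and some $g\in L^2(m)$, satisfy*
$$\int|g(y)|^2d\rho\le1,\qquad\Big|\int f\otimes\bar g\,d\rho\Big|\ge\varepsilon.$$

*Proof.* We show that each such $q$ supplies $\gg p$ rows correlated with the window of $x$, for a set of $x$ of measure bounded below. Different primes supply different rows, while Lemma 1 allows only $O(p)$ in all.

We may assume that $p$ is large. Let $R\ge1$ bound the norms of the steps, and put
$$\theta=\frac1{2R},\qquad N=\lfloor\theta H\rfloor,\qquad L=\Big\lfloor \frac H{100p}\Big\rfloor,\qquad K=\lceil4/\varepsilon^2\rceil.$$
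Fix $q,\rho,g$ as in the statement, and a $\rho^*$-typical pair $(x,y)$ with $y\in X_0$.

*Step 1: repeated windows of $y$.* Call a time $n\in[0,N)$ *admissible* if $[pn,p(n+L))$ lies in a tile $i$ of $x$, and $[qn,q(n+L))$ lies in a tile $j$ of $y$. At most $4\theta p$ ends of tiles are involved, and gaps between tiles have $\ell$-length zero. So at least $9/10$ of the times are admissible.

Colour tile $j$ of $y$ by its type and by the class of $s_j(y)-s_0(y)$ in $\Gamma/\Gamma_0$. By Lemma 5, these differences stay within bounded distance of $V$. So the number of colours is at most a constant $N_0$.

Call two admissible times *equivalent* if their $y$-tiles have the same colour and their $y$-levels $qn-s_j(y)$ agree. Equivalent times have the same $g$-window. Since $\Gamma_0\subset qG$, the colour determines the $y$-level modulo $q$. Hence there are at most $2N_0dH/q$ equivalence classes.

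*Step 2: the corresponding levels of $x$.* Write $l(n)=pn-s_i(x)$. Let $n\ne n'$ be equivalent, with $y$-tiles $j\ne j'$. Then
$$\gamma=q(n'-n)=s_{j'}(y)-s_j(y)$$
is a nonzero element of $\Gamma$ of norm at most $R(\theta q+1)<q$. Thus $\gamma\notin q\Gamma$. Since
$$q\,\big(l(n')-l(n)\big)\in p\gamma+q\Gamma,$$
the difference $l(n')-l(n)$ has order exactly $q$ in $G/\Gamma$.

Moreover, $q$ times this difference is a signed sum of $O(q^2)$ steps. So all such differences lie in a finite set $\Phi_q\subset G$, independent of $(x,y)$, whose elements have order $q$ in $G/\Gamma$. In particular, the sets $\Phi_q$ are disjoint for distinct $q$.

*Step 3: many correlations.* Let $z_n=z(T^{pn}x)$ be the $f$-window. Call distinct equivalent times $n,n'$ *neighbours* if $|\langle z_n,z_{n'}\rangle|\ge\varepsilon^2/4$.

By (F2), all windows have limiting norm at most $1$. Also, the inner product of $z_n$ with the common $g$-window of its class has limit $\int f\otimes\bar g\,d\rho$. Hence the sum of the windows of any $K$ equivalent times has limiting norm at least $K\varepsilon$. Since $K+K^2\varepsilon^2/4<K^2\varepsilon^2$, any $K$ equivalent times include two neighbours.

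Put $M=\theta p/(32KN_0d)$, which is at least $1$ for large $p$. By greedy selection, at most $2KM$ members of a class have fewer than $M$ neighbours. Over all classes, this accounts for at most $\theta H/4$ times. So at least half of all $n\in[0,N)$ have at least $M$ neighbours.

*Step 4: counting.* Let $E_q$ be the set of $x\in X^*$ lying in some level $l$ of a tower such that, for at least $M$ elements $\phi\in\Phi_q$, some type $a$ satisfies
$$|\langle z(x),W_{a,l+\phi}\rangle|\ge\varepsilon^2/4.$$
This is an ultraproduct of measurable sets.

By Steps 2 and 3, for almost every $(x,y)$ with $y\in X_0$ we have $T^{pn}x\in E_q$ for at least half of the $n\in[0,N)$. Integrate this proportion at each index $k$ and take the limit. Invariance of $\pi$ and (F1) give
$$\pi^*(E_q)\ge\tfrac12m^*(X_0).$$

On the other hand, $\|z(x)\|\le2$ for $\pi^*$-almost every $x$. By Lemma 1, at most $O(Ad^2p/\varepsilon^4)$ pairs $(a,j)$ satisfy $|\langle z(x),W_{a,j}\rangle|\ge\varepsilon^2/4$. The $\Phi_q$ are disjoint and $M\gg\varepsilon^2p$, so $x$ belongs to $O(A\varepsilon^{-6})$ of the sets $E_q$. Integrating bounds the number of primes $q$. ∎

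**Proof of Theorem C.** We may assume that $\varepsilon<1$. Let $Q$ be the set to be bounded, and put $c_{pq}=\int f_p(x_p)\overline{f_q(x_q)}\,d\rho$. Then $|c_{pq}|\le1$, and Cauchy–Schwarz gives
$$\varepsilon^2|Q|^2\le\sum_{p,q\in Q}|c_{pq}|.$$
The law of $(x_p,x_q)$ is an ergodic $(p,q)$-joining. If no active joining exists, then $c_{pq}=0$ for $p\ne q$, and $|Q|\le\varepsilon^{-2}$.

Otherwise, consider the pairs $p\ne q$ with $|c_{pq}|\ge\varepsilon^2/2$. By Proposition 8, only $O(|Q|)$ of them contain a resonant prime. By Proposition 7, the primes in the remaining pairs are bounded. Therefore
$$\varepsilon^2|Q|^2\le C'|Q|+\tfrac12\varepsilon^2|Q|^2,$$
where $C'$ depends only on the system, $A$ and $\varepsilon$. ∎

## 7. Proof of Theorem A

Assume that $|f|\le1$ and that the averages have a nonzero limit along a sequence $N_l$. Let $\mathbb D$ be the closed unit disc. Pass to a subsequence along which the empirical measures of $(n,u(n),T^ny)$, for $n\le N_l$, converge to a measure $\xi$ on $\widehat{\mathbb Z}\times\mathbb D\times Y$.

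The $Y$-marginal of $\xi$ is a countable combination of ergodic measures. So there is an ergodic measure $m$, with set of generic points $X$, such that
$$c=\int F\,d\xi\ne0,\qquad\text{where }F(z,w,y')=w\,(f1_X)(y').$$
Put $\eta=|c|/10$.

**Choosing primes.** The functions $1_{p\mid z}-1/p$ are orthogonal in $L^2(\xi)$, with squared norms at most $1/p$. Bessel's inequality gives
$$\sum_p\frac1p\,\big|\mathbb E_\xi(F\mid p\text{ divides }z)-c\big|^2\le1.$$
So the primes for which this conditional mean is within $\eta$ of $c$ have divergent reciprocal sum. Consequently there are sets $\mathcal P$ of such primes, of arbitrarily large size, contained in intervals $(P,(1+\eta)P]$ with $P\ge2/\eta$. Fix one.

Extend $u$ by zero to $\mathbb Z$. Take a subsequential limit $\rho$ of the empirical measures of
$$\big(u(n+\cdot),\ (T^{pn}y)_{p\in\mathcal P}\big)\in\mathbb D^{\mathbb Z}\times Y^{\mathcal P},\qquad n\le\frac{N_l}{(1+\eta)P}.$$
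It is invariant under $S=\text{shift}\times\prod_pT^p$. Let $w$ be the zeroth coordinate in $\mathbb D^{\mathbb Z}$, and let $y_p$ be the other coordinates. By (2), the spectral measure of $\bar w$ is at most Lebesgue measure.

We have $u(pn)=u(p)u(n)$ unless $p\mid n$. Hence the law of $(u(p)w,y_p)$ differs from the $\mathbb D\times Y$-marginal of $\xi(\,\cdot\mid p\text{ divides }z)$ by at most $2\eta+2/p$ in total variation norm. This holds up to $o(1)$ for the empirical measures, and the norm is lower semicontinuous under weak limits. Thus
$$\Big|\int w\,(f1_X)(y_p)\,d\rho\Big|\ge|c|-4\eta\qquad(p\in\mathcal P). \tag{5}$$

The law of $y_p$ is at most $(1+\eta)P$ times the $Y$-marginal of $\xi$. Its restriction $\pi_p$ to $X$ is therefore absolutely continuous with respect to $m$. It is also $T^p$-invariant, with mass at most $1$.

If $m$ has singular spectrum, then $(f1_X)(y_p)$ has singular spectral measure. It is then orthogonal to $\bar w$, contradicting (5). So $m$ has balanced finite rank.

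**Replacing $f$ by flat functions.** We construct $g_p\in L^2(m)$, extended by zero off $X$, with two properties. The first is
$$\Big|\int w\,(f1_X-g_p)(y_p)\,d\rho\Big|\le2\eta. \tag{6}$$
The second is that, on each ergodic component of $(X,m,T^p)$, the function $g_p$ has $L^2$ norm at most $1$ and agrees with an $A$-flat function. Here $A$ depends only on $f$, $m$ and $\eta$.

*Case 1: $T^p$ is ergodic for $m$.* Then $\pi_p$ is a multiple of $m$. The singular part of $f$ contributes nothing to (5). Let $g_p=g$ be a fixed flat spectral truncation of $f$ within $\eta$ of its absolutely continuous part in $L^2(m)$.

*Case 2: $T^p$ is not ergodic for $m$.* Then $X$ splits into $p$ cyclically permuted sets $X^{(r)}$, with ergodic measures $m_r=p\,m|_{X^{(r)}}$. Write $\pi_p=\sum_r\alpha_rm_r$.

The $T^p$-spectral measure of $f$ in $L^2(\pi_p)$ has mass at most $1$. So there is a Borel subset $\Theta$ of the circle, of Lebesgue measure at least $1-\eta^2$, on which it is at most $\eta^{-2}$ times Lebesgue measure. Put $g=1_\Theta(U^p)f$. Then $\|g\|_{L^2(m_r)}\le1$ for every $r$. Replacing $f$ by $g$ changes the integral in (5) by at most $\mathrm{Leb}(\Theta^c)^{1/2}\le\eta$.

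If $\alpha_r\ge\eta/p$, the $T^p$-spectral density $\psi_r$ of $g$ in $L^2(m_r)$ is at most $p\eta^{-3}$. The $T$-spectral density of $g1_{X^{(r)}}$ in $L^2(m)$ is $t\mapsto\psi_r(pt)/p$, so this function is $\eta^{-3}$-flat. Let $g_p=g$ on these components and $g_p=0$ on the others. The others have total $\pi_p$-mass at most $\eta$, so (6) holds.

**Conclusion.** Decompose $\rho$ into ergodic components. In almost every component, each $y_p$ either lies almost surely outside $X$, or has as its law an ergodic component of $(X,m,T^p)$. Apply Theorem C, with $\varepsilon=\eta$, in each component and integrate. Together with (5) and (6), this gives
$$(|c|-6\eta)|\mathcal P|\le\sum_{p\in\mathcal P}\Big|\int w\,g_p(y_p)\,d\rho\Big|\le\eta|\mathcal P|+C,$$
with $C$ independent of $\mathcal P$. Since $|c|=10\eta$, this fails for large $|\mathcal P|$. ∎

## 8. Proof of Corollary B

Case 4 is immediate from Theorem A.

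To treat a one-sided sequence, extend it to the left by a constant and take its orbit closure under the shift. Apart from one fixed point, all ergodic measures are then carried by its $\omega$-limit set.

### Case 1: linear complexity

Let $X$ be a subshift whose complexity satisfies $c(n)\le Cn$ for infinitely many $n$. By Cyr and Kra [CK], such a subshift has finitely many nonatomic ergodic measures. The atomic ones are periodic, so they are countable in number and have discrete spectrum.

Let $m$ be nonatomic and ergodic. We use the Rauzy graph towers of Boshernitzan and Ferenczi (see [Fe]).

If $c(n)\le Cn$ and $n$ is large, some $H\in[n/2,n)$ satisfies $c(H+1)-c(H)\le3C$. Consider the graph whose vertices are the words of length $H$ and whose edges are the words of length $H+1$. Call an edge *plain* if it is the only edge leaving its source and the only edge entering its target. At most $12C$ edges are not plain.

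Identify each vertex with its cylinder, centred at the origin. Cycles of plain edges are finite orbits and have measure zero. The remaining vertices form at most $12C$ maximal paths of plain edges. These paths are Rokhlin towers of height at most $c(H)\le2CH$, and their levels approximate all measurable sets as $H\to\infty$.

Pass to a subsequence along which the number of towers is constant, and their measures and the ratios $\text{height}/H$ converge. If every tower of height $o(H)$ has measure tending to zero, then $m$ has balanced finite rank.

Otherwise there are towers $E$ of height $h=o(H)$ and measure at least $\beta>0$. We show that $m$ then has singular spectrum.

The base of $E$ has measure at least $\beta/h$, so it meets its translate by some $1\le r\le h/\beta$. Its word therefore has period $r=o(H)$, and every point of $E$ is $r$-periodic on $[-H/4,H/4]$. Approximating by cylinder functions, we obtain
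$$\|(U^{jr}f-f)1_E\|\to0$$
for every fixed $j$ and every $f\in L^2(m)$.

Let $f$ be $A$-flat. Then $\sum_{1\le j\le J}|\langle f1_E,U^{jr}f\rangle|^2\le A\|f1_E\|^2$, so
$$J\|f1_E\|^4\le A\|f1_E\|^2+o(1)$$
for every $J$. Hence $\|f1_E\|\to0$. The same holds for each $U^if$. The $L^1$ ergodic theorem for $|f|^2$ now gives $m(E)\|f\|^2\to0$, so $f=0$.

Thus $m$ has singular spectrum, and Theorem A applies.

### Case 2: interval exchanges

By uniform approximation, assume that $f$ is a step function. Only $O(n)$ points meet a discontinuity of $T$ or $f$ within $n$ iterates. Between consecutive such points, the word $(f(T^ix))_{i<n}$ is constant. So $c(n)=O(n)$, and Case 1 applies.

### Case 3: morphic sequences

By Cobham's theorem [AS, Theorem 7.5.1], $a$ is a letter-to-letter image of a fixed point $b=\sigma^\infty(b_0)$ of a non-erasing substitution $\sigma$ on an alphabet $\mathcal A$. Let $M$ be the incidence matrix of $\sigma$.

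Write $b=\sigma^k(b_0)\sigma^k(b_1)\cdots$. Put $\chi_k(n)=(\alpha,j)$ if position $n$ is at place $j$ of a block $\sigma^k(\alpha)$ in this decomposition. Then $\chi_{k+1}(n)$ determines $\chi_k(n)$. So $\chi(n)=(\chi_k(n))_k$ lies in an inverse limit $\mathcal K$ of finite sets, and $a(n)$ is a continuous function of $\chi(n)$.

Let $m$ be an ergodic measure on the $\omega$-limit set of $\chi$ in $\mathcal K^{\mathbb Z}$. The values of $\chi_k(0)$ partition this set into at most $|\mathcal A|$ towers. The vectors $\beta_k$ of base measures satisfy $\beta_k=M\beta_{k+1}$. We distinguish two cases.

*Suppose that $\beta_k\not\to0$.* Call a letter $\alpha$ *bounded* if $|\sigma^k(\alpha)|$ is bounded. The events that $\chi_k(0)$ carries a bounded letter decrease to a set of positive measure. This set is invariant, because the heights of the other towers tend to infinity. Hence it has full measure.

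The shift of $\sigma$ has only finitely many orbits consisting of bounded letters [BPR, §4]. So each process $\chi_k$ is periodic under $m$, and the number of possibilities for its law is bounded independently of $k$. Since each process determines the preceding ones, there are finitely many such $m$. All have discrete spectrum.

*Suppose that $\beta_k\to0$.* Then the towers generate, and $(\beta_k)$ determines $m$. Let $\mathcal C$ be the cone of nonnegative sequences $(\gamma_k)$ with $\gamma_k=M\gamma_{k+1}$. Its dimension is at most $|\mathcal A|$.

The elements of $\mathcal C$ correspond to the finite tail-invariant measures on the Bratteli path space $\mathcal K$. Distinct extreme rays give mutually singular measures, which are linearly independent. So there are at most $|\mathcal A|$ extreme rays.

The sequence $(\beta_k)$ spans one of them. Indeed, if $\gamma\in\mathcal C$ and $\gamma\le\beta$, the functions equal to $\gamma_k(\alpha)/\beta_k(\alpha)$ on tower $\alpha$ form a bounded martingale. Its limit is shift-invariant because $\beta_k\to0$, so it is constant. In particular, there are finitely many such $m$.

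The map $(\gamma_k)\mapsto(\gamma_{k+1})$ is a linear bijection of $\mathcal C$, so it permutes the extreme rays. Hence $\beta_{jr}=\vartheta^j\beta_0$ for some $r\ge1$ and $0<\vartheta<1$. Along a subsequence of the indices $k=jr$, each tower either has measure tending to zero or has height comparable to $\vartheta^{-j}$. So $m$ has balanced finite rank.

In both cases the hypotheses of Theorem A hold. ∎
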